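\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\pp}{\mathsf p}

\title[Nonlinear boundary layer tails]{Boundary layer tails and first-order expansions in nonlinear periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the term of order $\e$ in the periodic homogenization of nonlinear monotone elliptic systems with Dirichlet conditions. The obstacle is a boundary layer whose gradient is of order one, so that it cannot be linearized. We show that the nonlinear boundary layer system is well posed in every half-space, and that its solution converges to a constant tail whenever the normal is irrational. The tail is H\"older continuous in the normal, the data and the macroscopic gradient. We deduce a first-order expansion in every smooth domain whose normal is irrational almost everywhere. The rate is algebraic in uniformly convex domains, and in almost every rotated copy of any smooth domain. We assume that the homogenized solution and the cell correctors are classical, which is always true for scalar equations and for planar systems. The proof extends to nonlinear systems Prange's combination of Poisson kernel asymptotics with ergodicity along the boundary.
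\end{abstract}

\maketitle

\section{Introduction}

We study, up to and including the order $\e$, the solution $u^\e(x)\in\R^N$ of the nonlinear system
\begin{equation}\label{sys}
\left\{\begin{array}{rll}
-\nabla\cdot a\left(\frac x\e,\nabla u^\e\right)&=f,&x\in\Omega,\\[2pt]
u^\e&=g(x)+\e\varphi\left(x,\frac x\e\right),&x\in\partial\Omega.
\end{array}\right.
\end{equation}
The choice $\varphi=0$ is the usual Dirichlet problem. The amplitude $\e$ is the one at which oscillations of the data change the gradient by a quantity of order one. If $a$ is linear and $f=g=0$, then $u^\e/\e$ solves the oscillating Dirichlet problem of G\'erard-Varet and Masmoudi \cite{GM12}.

Here $d\geq2$, $N\geq1$ and $\M:=\R^{N\times d}$. The map $a=a(y,\xi):\R^d\times\M\to\M$ satisfies, for some $\lambda>0$:
\begin{description}
\item[(A1) ellipticity] $D_\xi a(y,\xi)\eta:\eta\geq\lambda|\eta|^2$ and $|D_\xi a(y,\xi)|\leq\lambda^{-1}$;
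\item[(A2) periodicity] $a(\cdot,\xi)$ is $\Z^d$-periodic;
\item[(A3) regularity] $a$ is $C^\infty$ and $|\nabla_ya(y,\xi)|\leq\lambda^{-1}(1+|\xi|)$.
\end{description}
On the data we assume:
\begin{description}
\item[(B1) domain] $\Omega\subset\R^d$ is bounded and $C^\infty$, with inward unit normal $n$;
\item[(B2) regularity] $f,g\in C^\infty(\overline\Omega)$ and $\varphi\in C^\infty(\overline\Omega\times\T^d)$.
\end{description}
No variational structure and no smallness are required.

\subsection{Two-scale expansions in the interior}

For $\xi\in\M$, let $\chi(\cdot,\xi)\in H^1(\T^d)$ be the mean-zero solution of $\nabla\cdot a(y,\xi+\nabla\chi)=0$, and set
\[
F(y,\xi):=\xi+\nabla_y\chi(y,\xi),\qquad a^0(\xi):=\int_{\T^d}a(y,F(y,\xi))\,dy.
\]
The map $a^0$ is Lipschitz and strongly monotone. It is classical that $u^\e$ converges to the solution $u^0$ of $-\nabla\cdot a^0(\nabla u^0)=f$ with $u^0=g$ on $\partial\Omega$.

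Let $\Xi$ be the set of $\xi$ for which $F(\cdot,\xi)$ is H\"older continuous. By Schauder theory and the implicit function theorem, $\Xi$ is open and $\chi$ is smooth on $\T^d\times\Xi$. On $\Xi$, the derivative $B^0:=Da^0$ is the homogenized tensor of
\[
B(y,\xi):=D_\xi a(y,F(y,\xi)).
\]
Solutions of nonlinear systems can be singular, so our results on \eqref{sys} are stated under the hypothesis
\begin{description}
\item[(R) classical limit] $\nabla u^0$ is H\"older continuous on $\overline\Omega$, with values in $\Xi$.
\end{description}
It implies $u^0\in C^\infty(\overline\Omega)$. It holds automatically in each of the following cases:
\begin{itemize}
\item $N=1$, by De Giorgi--Nash theory \cite{LU68};
\item $d=2$, by Meyers' estimate for the differentiated system \cite{Gi83};
\item $a$ is linear;
\item $a(\cdot,0)=0$ and $f,g$ are small in $C^3$, by the implicit function theorem.
\end{itemize}

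In the next formulas $F$ and $B$ are evaluated at $(y,\nabla u^0(x))$. Put $u^1(x,y):=\chi(y,\nabla u^0(x))$. Let $u^2(x,\cdot)$ be the periodic mean-zero solution of
\[
-\nabla_y\cdot j=\nabla_x\cdot a(y,F)+f,\qquad j:=B(\nabla_xu^1+\nabla_yu^2).
\]
It exists because the right-hand side has mean zero. We set
\[
\bar\jmath:=\int_{\T^d}j\,dy,\qquad f^1:=\nabla\cdot\bar\jmath,\qquad U^\e:=u^0+\e u^1\left(x,\tfrac x\e\right)+\e^2u^2\left(x,\tfrac x\e\right).
\]
The flux of $U^\e$ is $a(y,F)+\e j+O(\e^2)$ at $y=x/\e$. If a smooth function $q(x,y)$ is periodic with mean zero in $y$, then $q(x,x/\e)$ is the divergence of a field which is $O(\e)$ in $L^\infty$. Applying this to $q=\nabla_x\cdot j-f^1$ gives
\begin{equation}\label{residual}
\nabla\cdot a\left(\tfrac x\e,\nabla U^\e\right)+f=\e f^1+\nabla\cdot O(\e^2).
\end{equation}
In the absence of a boundary, such expansions can be continued to all orders \cite{CS04}.

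\subsection{Boundary layers: previous results}

On $\partial\Omega$, the difference $u^\e-U^\e$ is $\e\psi_x(x/\e)+O(\e^2)$, where
\[
\psi_x:=\varphi(x,\cdot)-u^1(x,\cdot).
\]
Zooming in on a boundary point leads to a system in $\Omega_{n,z}:=\{y:(y-z)\cdot n>0\}$:
\begin{equation}\label{bl}
\left\{\begin{array}{rll}
-\nabla\cdot a\bigl(y,F(y,\xi)+\nabla v\bigr)&=0,&y\in\Omega_{n,z},\\
v&=\psi,&y\in\partial\Omega_{n,z}.
\end{array}\right.
\end{equation}
One expects $v$ to tend to a constant, the \emph{tail}, away from the boundary. One also expects this constant to be the Dirichlet datum of a slowly varying correction of order $\e$.

For linear systems this picture is established. Rational normals were treated in \cite{MV97,AA99}, and Diophantine normals in \cite{GM11}. Prange \cite{Pr13} obtained the tail for every irrational normal, and showed that the convergence can be slower than any given power. The passage to uniformly convex domains is due to G\'erard-Varet and Masmoudi \cite{GM12}. Almost optimal rates were then proved in \cite{AKMP17,SZ18}, and domains of finite type were handled in \cite{Zh18}. H\"older continuity of the tail in the normal was shown in \cite{FZ19,SZ20}. See also \cite{Mo26} for a recent cell problem describing the boundary density, and \cite{BFJR24} for random coefficients.

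Nonlinear results rest mostly on the maximum principle. Fully nonlinear equations in nondivergence form are treated in \cite{Fe14,FK17}. The work closest to ours is by Feldman and Zhang \cite{FZ19}. They study the half-space problem for scalar, positively homogeneous equations in divergence form, and find that the tail can be discontinuous at rational directions. For monotone equations and systems, the quantitative theory bounds the homogenization error, see for instance \cite{WXZ18,FN21}, but does not identify the contribution of the boundary. To our knowledge, the term of order $\e$ in \eqref{sys} had not been determined in a curved domain for nonlinear $a$, even when $N=1$ and $\varphi=0$.

\subsection{Outline of the results and of the strategy}

We measure the irrationality of $n\in\mathbb S^{d-1}$ at scale $r\geq1$ by
\[
\Delta(n,r):=\sum_{k\in\Z^d\setminus\{0\}}\frac{|k|^{-d-1}}{1+r^{1/3}|k-(k\cdot n)n|}.
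\]
One has $cr^{-1/3}\leq\Delta(n,r)\leq C$. Moreover, $\Delta(n,r)\to0$ as $r\to\infty$ if and only if $n\notin\R\mathbb Q^d$.

Fix a compact set $\mathcal K\subset\Xi$ and a bounded set $\mathcal B\subset C^2(\T^d;\R^N)$, the latter with the $C^1$ distance. A \emph{parameter} is a point $\pp=(\xi,\psi,n,z)\in\mathcal K\times\mathcal B\times\mathbb S^{d-1}\times\R^d$.

\begin{theo}\label{thm1}
Assume (A1)--(A3).
\begin{enumerate}
\item For every $\pp$, system \eqref{bl} has a unique weak solution $v_\pp\in H^1_{loc}(\overline{\Omega_{n,z}})$ such that
\[
\sup_{r\geq1}r^{1-d}\int_{\Omega_{n,z}\cap B(z,r)}|\nabla v_\pp|^2<\infty.
\]
\item There are $C,\alpha>0$ and a H\"older continuous function $\mu:\mathcal K\times\mathcal B\times\mathbb S^{d-1}\to\R^N$ such that, whenever $t:=(y-z)\cdot n\geq1$,
\[
\|v_\pp-\mu(\xi,\psi,n)\|_{L^2(B(y,1))}\leq C\Delta(n,t)^\alpha.
\]
\end{enumerate}
In particular, for every $n\notin\R\mathbb Q^d$, the boundary layer converges to a tail which does not depend on $z$.
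\end{theo}

A formula for $\mu$ is given in \eqref{defm}--\eqref{defmu}. There is no conflict with the discontinuity in \cite{FZ19}, since a nonlinear homogeneous map is not differentiable at the origin.

Let $\bar u^1$ solve the linearized homogenized problem
\begin{equation}\label{ubar}
\left\{\begin{array}{rll}
-\nabla\cdot B^0(\nabla u^0)\nabla\bar u^1&=f^1,&x\in\Omega,\\
\bar u^1&=\mu\bigl(\nabla u^0(x),\psi_x,n(x)\bigr),&x\in\partial\Omega,
\end{array}\right.
\end{equation}
in the sense of transposition (see \eqref{transp}). Set $\Delta_\e:=\int_{\partial\Omega}\Delta(n(x),\e^{-1})\,dS$. Our main result is the following.

\begin{theo}\label{thm2}
Assume (A1)--(A3), (B1), (B2) and (R). There are $C,\alpha>0$ such that, for $\e$ small enough,
\begin{equation}\label{mainL2}
\bigl\|u^\e-u^0-\e\chi\left(\tfrac x\e,\nabla u^0\right)-\e\bar u^1\bigr\|_{L^2(\Omega)}\leq C\e\Delta_\e^\alpha.
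\end{equation}
Moreover, for every $\omega\Subset\Omega$,
\begin{equation}\label{mainH1}
\bigl\|u^\e-U^\e-\e\bar u^1-\e^2D_\xi\chi\left(\tfrac x\e,\nabla u^0\right)\nabla\bar u^1\bigr\|_{H^1(\omega)}\leq C_\omega\e\Delta_\e^\alpha.
\end{equation}
\end{theo}

\begin{cor}\label{cor}
If $n(x)\notin\R\mathbb Q^d$ for almost every $x\in\partial\Omega$, the errors in Theorem \ref{thm2} are $o(\e)$. If $\Omega$ is uniformly convex, they are $O(\e^{1+\alpha/6})$. The same rate holds in almost every rotated copy of any smooth bounded domain, provided (R) holds there.
\end{cor}

Some condition on the normal is needed. Already for linear equations, a flat rational face makes the first-order term depend on the sequence $\e\to0$ \cite{MV97,AA99}. Our exponent $\alpha$ is not optimal, and for linear systems in convex domains the rates of \cite{AKMP17,SZ18} are better. Oscillating data of amplitude one are not covered when $a$ is nonlinear.

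The key idea comes from \cite{Pr13}. There, the boundary layer is written as a Poisson integral. The kernel is replaced by the homogenized one, multiplied by an oscillating factor, and this factor is averaged by ergodicity along the boundary.

System \eqref{bl} has no Poisson kernel, and linearizing it gives the wrong tail (Section \ref{secex}). We therefore keep the linearization error as a source term. This error is quadratic in $\nabla v$, and we prove that the energy of $v$ in a ball of radius $r$ is $O(r^{d-1})$. Seen from far away, the error is thus a \emph{surface density}, on which the Poisson kernel acts as it does on boundary data. We then show that this density depends only on the local geometry, so that it is a continuous function on the torus. At that point the ergodic argument applies.

Several other ingredients are borrowed. The energy bound is a Campanato iteration built on the estimates of Avellaneda and Lin \cite{AL87}. Large-scale regularity through linearization around correctors was developed in \cite{AFK21}; see also \cite{NS19}. Duality with truncated correctors and flux correctors is standard in the linear theory \cite{Sh18}. Poisson kernel expansions were used to compute homogenized boundary data in \cite{AKMP17}.

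\subsection{Organization of the paper}

Section \ref{seclin} reviews the linear estimates. Section \ref{secwp} contains the energy bound and the well-posedness of \eqref{bl}. In Section \ref{secrep} we derive an integral representation and uniform bounds. Section \ref{secpoi} turns this representation into an asymptotic Poisson formula. The theorems are proved in Section \ref{secerg}, and Section \ref{secex} gives an example.

\subsection{Notations}

We work at the microscopic scale and treat two cases together:
\begin{description}
\item[(H)] $\cU=\Omega_{n,z}$. In this case we put $\e=0$ in all formulas.
\item[(D)] $\cU=\e^{-1}\Omega$, with $\e$ small. We take $\mathcal K=\nabla u^0(\overline\Omega)$ and $\mathcal B=\{\psi_x:x\in\overline\Omega\}$.
\end{description}
We write $\Sigma:=\partial\cU$, $t(y):=\operatorname{dist}(y,\Sigma)$ and $D(y,r):=B(y,r)\cap\cU$. Near $\Sigma$, $n$ is the inward normal at the closest point. We set $X(y):=\xi$ in case (H), and $X(y):=\nabla u^0(\e y)$ in case (D). The field $X$ is $C\e$-Lipschitz.

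A measurable tensor is \emph{elliptic} if it satisfies the bounds in (A1), and a star denotes the adjoint. Constants do not depend on $\e$ or $\pp$. The positive exponents $\alpha,\beta$ may decrease from line to line. Finally, $\zeta$ is a smooth function with $\zeta=0$ on $(-\infty,\frac12]$ and $\zeta=1$ on $[1,\infty)$.

\section{Review of the linear estimates}\label{seclin}

A ball $B(y,r)$ is \emph{admissible} if it is contained in $\cU$, or if $y\in\Sigma$ and $\e r\leq c_0$, with $c_0$ small depending on $\Omega$. Write $D_r=D(y,r)$, and consider weak solutions of
\begin{equation}\label{lin}
\nabla\cdot(\tilde B\nabla Z+G)=0\quad\text{in }D_r,\qquad Z=0\quad\text{on }\Sigma\cap B(y,r).
\end{equation}

\begin{lem}\label{known}
Let $\tilde B$ be elliptic, let $B(y,r)$ be admissible, and let $Z$ solve \eqref{lin}.
\begin{enumerate}
\item[(a)] (Meyers, see \cite{Gi83}.) There is $q>2$ such that, if $G=0$,
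\[
\Bigl(\fint_{D_{r/2}}|\nabla Z|^q\Bigr)^{2/q}\leq C\fint_{D_r}|\nabla Z|^2.
\]
\item[(b)] (Avellaneda--Lin \cite{AL87}, see also \cite{Sh18}.) If $G=0$ and $\tilde B=B(\cdot,\xi)$ with $\xi\in\mathcal K$, then
\[
\sup_{D_{r/2}}|\nabla Z|^2\leq C\fint_{D_r}|\nabla Z|^2.
\]
\item[(c)] (Caccioppoli's inequality, combined with Nash's inequality.) If $B(y,r)\subset\cU$, then
\[
\fint_{D_{r/2}}|\nabla Z|^2\leq\frac C{r^2}\Bigl(\fint_{D_r}|Z|\Bigr)^2+C\fint_{D_r}|G|^2.
\]
\end{enumerate}
\end{lem}

A weak form of (b) survives perturbations which are small on average.

\begin{lem}\label{step}
There are $\theta\in(0,\frac1{64}]$ and $\kappa>0$ with the following property. In the setting of Lemma \ref{known}, if $\fint_{D_r}|\tilde B-B(\cdot,\xi)|\leq\kappa$ for some $\xi\in\mathcal K$, then
\[
\int_{D_{\theta r}}|\nabla Z|^2\leq\theta^{d-\frac12}\int_{D_r}|\nabla Z|^2+C\int_{D_r}|G|^2.
\]
\end{lem}

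\begin{proof}
Subtract from $Z$ the solution of \eqref{lin} in $H^1_0(D_r)$, whose energy is at most $C\int_{D_r}|G|^2$. Call $Z_1$ the difference. Let $Z_2$ solve the homogeneous system with coefficients $B(\cdot,\xi)$ in $D_{r/2}$, with the boundary values of $Z_1$. By H\"older's inequality and (a),
\[
\int_{D_{r/2}}|\nabla(Z_1-Z_2)|^2\leq C\int_{D_{r/2}}|\tilde B-B|^2|\nabla Z_1|^2\leq C\kappa^{1-\frac2q}\int_{D_r}|\nabla Z_1|^2.
\]
Applying (b) to $Z_2$, we obtain the claim with $C(\theta^d+\kappa^{1-2/q})$ in place of $\theta^{d-1/2}$. It remains to choose $\theta$, and then $\kappa$.
\end{proof}

We also need the adjoint homogenized problem. Take
\begin{equation}\label{datah}
y_0\in\Sigma,\qquad r\geq1,\qquad\e r\leq\operatorname{diam}\Omega,\qquad|h|\leq r^{-d}1_{D(y_0,r)}.
\end{equation}
Let $\Phi$ be the Green potential which solves
\begin{equation}\label{dual}
-\nabla\cdot B^{0}(X)^*\nabla\Phi=h\quad\text{in }\cU,\qquad\Phi=0\quad\text{on }\Sigma.
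\end{equation}
Put $\rho(y):=r+|y-y_0|$, $\cP:=r\rho^{-d}$ and $A_s:=\{y\in\cU:s\leq\rho(y)<2s\}$. The weight $\cP$ has the size of a Poisson kernel. Summing over dyadic values of $\rho$ gives
\begin{equation}\label{weight}
c\leq\int_\Sigma\cP\,dS\leq C,\qquad\int_{\{t<s\}}\cP\leq Cs\quad(s>0).
\end{equation}

\begin{lem}\label{green}
One has $|\Phi|\leq C\rho\cP$, $|\nabla\Phi|\leq C\cP$ and $\|\nabla^2\Phi\|_{L^2(A_s)}\leq Crs^{-\frac d2-1}$. Furthermore,
\begin{equation}\label{holder}
|\nabla\Phi(y)-\nabla\Phi(\tilde y)|\leq C\Bigl(\frac{|y-\tilde y|}r\Bigr)^{1/2}\cP(y)\qquad\text{if }|y-\tilde y|\leq r.
\end{equation}
\end{lem}

\begin{proof}
The Green matrix $\mathcal G$ of \eqref{dual} obeys the scale-invariant bounds
\[
|\nabla_y^k\nabla_{\tilde y}^l\mathcal G(y,\tilde y)|\leq C|y-\tilde y|^{2-d-k-l},\qquad1\leq k+l\leq3.
\]
These are classical for constant coefficients in a half-space, and for smooth coefficients in a smooth bounded domain \cite{ADN64,So70}. Since $\mathcal G$ vanishes for $\tilde y\in\Sigma$, they give $|\nabla^k\Phi|\leq Cr\rho^{1-d-k}$ for $k=0,1,2$ and $|y-y_0|\geq4r$.

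Everywhere in $\cU$ they give $|\nabla\Phi|\leq Cr^{1-d}$, hence $|\Phi|\leq Cr^{2-d}$ on $D(y_0,16r)$. The local $W^{2,2d}$ estimate of \cite{ADN64} then yields
\[
\Bigl(\fint_{D(y_0,8r)}|\nabla^2\Phi|^{2d}\Bigr)^{1/(2d)}\leq Cr^{-d}.
\]
Morrey's inequality completes the proof.
\end{proof}

\section{Well-posedness of the nonlinear boundary layer}\label{secwp}

\subsection{A common form for the two problems}

For $\xi\in\mathcal K$ and $\eta\in\M$, let
\[
\cA(y,\xi,\eta):=a(y,F(y,\xi)+\eta)-a(y,F(y,\xi)),\qquad\cN(y,\xi,\eta):=\cA(y,\xi,\eta)-B(y,\xi)\eta.
\]
The derivative $D_\xi a$ is smooth and globally bounded. Therefore
\begin{equation}\label{quad}
|D_\xi a(y,F(y,\xi)+\eta)-B(y,\xi)|\leq C\min(1,|\eta|),\qquad|\cN|\leq C\min(|\eta|,|\eta|^2).
\end{equation}
By (A1) and (A3), both $\cA$ and $\cN$ satisfy
\begin{equation}\label{lip}
|\cA(y,\xi,\eta)-\cA(\tilde y,\tilde\xi,\tilde\eta)|\leq C(1+|\eta|)(|y-\tilde y|+|\xi-\tilde\xi|)+C|\eta-\tilde\eta|.
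\end{equation}

In case (H), $V$ denotes a solution of \eqref{bl}, and $\Psi:=\psi$. In case (D) we set
\[
V(y):=\e^{-1}(u^\e-U^\e)(\e y),\qquad\Psi(y):=\psi_{\e y}(y)-\e u^2(\e y,y).
\]
In both cases,
\begin{equation}\label{common}
-\nabla\cdot\bigl(\cA(y,X,\nabla V)+G\bigr)=\e^2f^1(\e y)\quad\text{in }\cU,\qquad V=\Psi\quad\text{on }\Sigma,
\end{equation}
where $|G|\leq C\e\bigl(\e+\min(1,|\nabla V|)\bigr)$. In case (D) this follows from \eqref{residual}. Indeed, $\nabla U^\e=F+O(\e)$, and shifting $F$ by $O(\e)$ changes $\cA$ by at most $C\e\min(1,|\eta|)$.

Since $f^1=\nabla\cdot\bar\jmath$, we may also write
\begin{equation}\label{common2}
\nabla\cdot\bigl(\cA(y,X,\nabla V)+G'\bigr)=0,\qquad|G'|\leq C\e.
\end{equation}
Moreover, $\cA(y,X,\nabla V)=\tilde B\nabla V$ with the elliptic tensor $\tilde B:=\int_0^1D_\xi a(y,F+s\nabla V)\,ds$. By \eqref{quad},
\begin{equation}\label{close}
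\fint_{D(y,r)}|\tilde B-B(\cdot,X(y))|\leq C\e r+C\Bigl(\fint_{D(y,r)}|\nabla V|^2\Bigr)^{1/2}.
\end{equation}
We lift the boundary data by $\ell:=(1-\zeta(t))\Psi$, so that $|\ell|+|\nabla\ell|\leq C1_{\{t<1\}}$.

\subsection{Growth of the energy}

\begin{lem}\label{energy}
There is $c_1>0$ with the following property. Let $y_0\in\Sigma$, $R\geq1$ and $\e R\leq c_1$. Suppose that $V$ solves \eqref{common2} in $D(y_0,R)$, with $V=\Psi$ on $\Sigma\cap B(y_0,R)$. Put
\[
E(r):=r^{1-d}\int_{D(y_0,r)}|\nabla V|^2.
\]
If $E(R)\leq\Lambda$, then $E(r)\leq C_\Lambda$ for $1\leq r\leq R$.
\end{lem}

\begin{proof}
The function $Z=V-\ell$ solves \eqref{lin} with source $G'+\tilde B\nabla\ell$. The squared $L^2$ norm of this source on $D(y_0,r)$ is at most $Cr^{d-1}$. Choose $c_1\leq c_0$ so that the first term on the right of \eqref{close} is at most $\kappa/2$. There is then $c_2>0$ such that Lemma \ref{step} applies whenever $E(r)\leq c_2r$. It gives
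\[
E(\theta r)\leq4\theta^{1/2}E(r)+C_1\leq\tfrac12E(r)+C_1.
\]
Let $K:=\max(\Lambda,2C_1)$. By induction, $E(\theta^iR)\leq K$ as long as $\theta^{i-1}R\geq\max(1,K/c_2)$. The other radii are handled by the monotonicity of the integral.
\end{proof}

\subsection{Stability, existence and uniqueness}

\begin{lem}\label{stab}
Consider case (H), and write $D_r=D(z,r)$. Let $L\geq1$, $\sigma\geq0$, and let $v,\tilde v\in H^1(D_L)$ satisfy
\[
\nabla\cdot\cA(y,\xi,\nabla v)=0,\qquad\nabla\cdot\bigl(\cA(y,\xi,\nabla\tilde v)+\tilde G\bigr)=0,\qquad|\tilde G|\leq\sigma(1+|\nabla\tilde v|).
\]
Suppose that $\tilde v-v=\varrho$ on $\Sigma\cap B(z,L)$, where $\varrho\in C^1(\overline{D_L})$ and $|\nabla\varrho|\leq\sigma$. Suppose also that $\int_{D_r}(|\nabla v|^2+|\nabla\tilde v|^2)\leq\Lambda r^{d-1}$ for $1\leq r\leq L$. Then, for these $r$,
\[
\int_{D_r}|\nabla(\tilde v-v)|^2\leq C_\Lambda\bigl(r^{d-\frac12}L^{-\frac12}+\sigma^2L^d\bigr).
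\]
\end{lem}

\begin{proof}
The function $Z=\tilde v-v-\varrho$ solves \eqref{lin} with the coefficients
\[
\hat B:=\int_0^1D_\xi a\bigl(y,F+s\nabla\tilde v+(1-s)\nabla v\bigr)\,ds
\]
and the source $\tilde G+\hat B\nabla\varrho$. The squared norm of this source in $L^2(D_L)$ is at most $C_\Lambda\sigma^2L^d$. By \eqref{quad}, $\fint_{D_r}|\hat B-B(\cdot,\xi)|\leq C(\Lambda/r)^{1/2}$, which is at most $\kappa$ for $r\geq r_\Lambda$. Iterating Lemma \ref{step} from $L$ down to $\max(r,r_\Lambda)$ gives
\[
\int_{D_r}|\nabla Z|^2\leq C_\Lambda\Bigl(\frac rL\Bigr)^{d-\frac12}\int_{D_L}|\nabla Z|^2+C_\Lambda\sigma^2L^d.
\]
The result follows.
\end{proof}

\begin{prop}\label{wp}
Part (1) of Theorem \ref{thm1} holds. With $V=v_\pp$ in case (H), one has in both cases
\begin{equation}\label{carleson}
\int_{D(y_0,r)}|\nabla V|^2\leq Cr^{d-1}\qquad(y_0\in\Sigma,\ r\geq1).
\end{equation}
\end{prop}

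\begin{proof}
In case (D), testing \eqref{common2} with $V-\ell$ gives $\int_\cU|\nabla V|^2\leq C\e^{1-d}$. This proves \eqref{carleson} for $\e r\geq c_1$. Lemma \ref{energy} gives the smaller radii.

In case (H), the theory of monotone operators provides a solution $v^R\in\ell+H^1_0(D(z,R))$ of the equation in $D(z,R)$. Its energy is at most $CR^{d-1}$. By Lemma \ref{energy}, $v^R$ satisfies \eqref{carleson} for $|y_0-z|\leq R/2$ and $r\leq R/2$. For $R'\geq R$, Lemma \ref{stab} with $\sigma=0$ and $L=R/2$ yields
\[
\int_{D(z,r)}|\nabla(v^R-v^{R'})|^2\leq Cr^{d-\frac12}R^{-\frac12}.
\]
Hence $v^R$ converges in $H^1_{loc}(\overline\cU)$ to a solution satisfying \eqref{carleson}. Uniqueness follows from Lemma \ref{stab} with $\sigma=0$ and $L\to\infty$.
\end{proof}

By uniqueness, $v_\pp$ depends on $z$ only through the half-space $\Omega_{n,z}$. For the same reason, replacing $z$ by $z+k$ with $k\in\Z^d$ translates $v_\pp$ by $k$.

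\section{Integral representation and uniform bounds}\label{secrep}

\subsection{The representation formula}

For $P\in\M$, let $\chi^*(y,\xi)P\in\R^N$ be the periodic mean-zero corrector of the adjoint linearized operator:
\[
\nabla_y\cdot B^*(P+\nabla_y\chi^*P)=0.
\]
The field $B^*(P+\nabla_y\chi^*P)-B^{0*}P$ is divergence free and has mean zero. It can therefore be written as $\nabla_y\cdot(\Upsilon P)$, where $(\Upsilon(y,\xi)P)_{ikl}$ is periodic and skew-symmetric in the space indices $k,l$. Both $\chi^*$ and $\Upsilon$ are linear in $P$ and smooth in $(y,\xi)$.

We define two linear maps on $\M$, depending on $(y,t,n,\xi)$:
\begin{align*}
HP&:=P+\zeta(t)\nabla_y\chi^*P+\zeta'(t)(\chi^*P)\otimes n,\\
\mathcal RP&:=B^*HP-B^{0*}P-\zeta(t)\nabla_y\cdot(\Upsilon P)-\zeta'(t)(\Upsilon P)n.
\end{align*}
For $t\geq1$, one has $\mathcal R=0$, and $H$ does not involve $n$. The effective source is
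\[
\cQ(y,t,n,\xi,\eta):=\mathcal R^*\eta+H^*\cN(y,\xi,\eta).
\]
It satisfies \eqref{lip}, with $|n-\tilde n|$ added to $|y-\tilde y|$. By \eqref{quad},
\begin{equation}\label{Qbound}
|\cQ|\leq C\bigl(1_{\{t<1\}}+|\eta|^2\bigr).
\end{equation}
We write $\cQ[V](y):=\cQ(y,t(y),n,X(y),\nabla V(y))$. Finally, let $b=b(\xi,n)$ be the $N\times N$ matrix given by $be:=\bigl(B^0(\xi)(e\otimes n)\bigr)n$. It is invertible by ellipticity. On $\Sigma$ it is evaluated at $\xi=X$.

\begin{prop}\label{rep}
For $h$ and $\Phi$ as in \eqref{datah}--\eqref{dual},
\begin{equation}\label{repf}
\int_\cU V\cdot h=\int_\Sigma b\Psi\cdot\partial_n\Phi\,dS-\int_\cU\cQ[V]:\nabla\Phi+\e^2\int_\cU f^1(\e y)\cdot\Phi+O(r^{-1/2}).
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $\Phi$ has bounded support. Set
\[
\tilde\Phi:=\Phi+\zeta(t)\chi^*(y,X)\nabla\Phi,\qquad Y:=\nabla\cdot\bigl(\zeta(t)\Upsilon(y,X)\nabla\Phi\bigr),\qquad\mathcal E:=|\nabla^2\Phi|+\e|\nabla\Phi|.
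\]
Then $\tilde\Phi\in H^1_0(\cU)$. By skew-symmetry $Y$ is divergence free, and it is compactly supported in $\cU$. Hence $\int\nabla V:Y=0$. The definitions of $H$ and $\mathcal R$ give
\[
\nabla\tilde\Phi=H\nabla\Phi+O(\mathcal E),\qquad B^*H\nabla\Phi=B^{0*}\nabla\Phi+\mathcal R\nabla\Phi+Y+O(\mathcal E).
\]
We test \eqref{common} with $\tilde\Phi$ and write $\cA=B\nabla V+\cN$. This yields
\[
\int_\cU\nabla V:B^{0*}\nabla\Phi+\int_\cU\cQ[V]:\nabla\Phi=\e^2\int_\cU f^1(\e y)\cdot\Phi+O\Bigl(\int_\cU(\e+|\nabla V|)\mathcal E\Bigr).
\]
On $\Sigma$ one has $\nabla\Phi=\partial_n\Phi\otimes n$. So the first integral equals $\int_\cU V\cdot h-\int_\Sigma b\Psi\cdot\partial_n\Phi\,dS$.

To estimate the error, let $s=2^ir$ with $i\geq0$. If $A_s$ is not empty, then $\e s\leq C$. By \eqref{carleson} and Lemma \ref{green},
\[
\int_{A_s}(\e+|\nabla V|)\mathcal E\leq Cs^{\frac{d-1}2}\,rs^{-\frac d2-1}=Crs^{-\frac32}.
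\]
The sum over $i$ is $O(r^{-1/2})$.

In case (H), apply this argument to $\Phi$ multiplied by a smooth cutoff at distance $R\gg r$ from $y_0$. The bounds of Lemma \ref{green} persist, and $h$ changes by $O(rR^{-d-1})$ in the region $\rho\approx R$. By \eqref{carleson} and Poincar\'e's inequality, $\fint_{D(y_0,CR)}|V|\leq CR^{1/2}$. So the change in $\int V\cdot h$ tends to $0$ as $R\to\infty$. The other integrals pass to the limit by dominated convergence, since \eqref{Qbound} and \eqref{carleson} give, in both cases,
\begin{equation}\label{QP}
\int_\cU|\cQ[V]|\,\cP\leq C\sum_{i\geq0}r(2^ir)^{-d}(2^ir)^{d-1}\leq C.
\end{equation}
This proves \eqref{repf}.
\end{proof}

\subsection{Boundedness and decay}

\begin{prop}\label{bounds}
For all $y\in\overline\cU$,
\begin{equation}\label{decay}
\int_{D(y,1)}|V|^2\leq C,\qquad\int_{D(y,1)}\bigl(|\nabla V|^2+|\cQ[V]|\bigr)\leq C(1+t(y))^{-3/2}.
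\end{equation}
There is also $t_0$ such that, for $t=t(y)\geq t_0$ and every $e\in\R^N$,
\begin{equation}\label{camp}
\|V-e\|_{L^2(B(y,1))}\leq C\Lambda_e,\qquad\text{where }\Lambda_e:=\fint_{B(y,t)}|V-e|+\e t.
\end{equation}
\end{prop}

\begin{proof}
The right-hand side of \eqref{repf} is bounded. This follows from \eqref{weight}, from \eqref{QP} and, in case (D), from $\int_\cU|\Phi|\leq Cr/\e\leq C\e^{-2}$. Taking the supremum over $h$, we get $\fint_{D(y_0,r)}|V|\leq C$. In particular, $\Lambda_0\leq C$ whenever $t(y)\geq1$.

Let $J(s):=\fint_{B(y,s)}|\nabla V|^2$ and $s_i:=\theta^ic_3t$. Here $c_3\leq\frac12$ is so small that the first term on the right of \eqref{close} is at most $\kappa/2$ at radius $s_0$. Lemma \ref{known}(c), applied to $V-e$, gives $J(s_0)\leq C\Lambda_e^2t^{-2}$. As long as $J(s_i)$ is below a fixed small constant, Lemma \ref{step} gives
\[
J(s_{i+1})\leq\theta^{-1/2}J(s_i)+C\e^2.
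\]
Consequently,
\begin{equation}\label{Ji}
J(s_i)\leq C\Lambda_e^2\,t^{-2}(t/s_i)^{1/2}.
\end{equation}
For $e=0$ and $s_i\geq1$, the right-hand side is at most $Ct^{-3/2}$. Thus, if $t\geq t_0$, the smallness condition propagates, and \eqref{Ji} holds for every $e$ down to radii of order one.

With \eqref{Qbound}, this proves the second bound in \eqref{decay} for $t\geq t_0$. Poincar\'e's inequality on the balls $B(y,s_i)$ gives
\[
\|V-e\|_{L^2(B(y,1))}\leq C\Lambda_e+C\sum_is_iJ(s_i)^{1/2}\leq C\Lambda_e\Bigl(1+\sum_i(s_i/t)^{3/4}\Bigr).
\]
This is \eqref{camp}, and the choice $e=0$ gives the first bound in \eqref{decay}. For $t(y)\leq t_0$, both bounds follow from \eqref{carleson} and Poincar\'e's inequality for $V-\ell$.
\end{proof}

\section{An asymptotic Poisson formula}\label{secpoi}

\subsection{The effective boundary density}

Fix a smooth radial function $\phi\geq0$ supported in $B(0,1)$. We require that $\phi(0)>0$, and that $\phi$ has integral $1$ on hyperplanes through the origin. Given $\pp=(\xi,\psi,n,z)$, write the points of $\Omega_{n,z}$ as $y=z+y'+tn$, with $y'\perp n$. Define
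\[
I_T(\pp,v):=\int_{\{0<t<T\}}\phi(y')\,\cQ(y,t,n,\xi,\nabla v)\,n\,dy.
\]
By \eqref{decay}, $I_\infty(\pp,v_\pp)$ is well defined and bounded, and
\begin{equation}\label{tailI}
|I_\infty(\pp,v_\pp)-I_T(\pp,v_\pp)|\leq CT^{-1/2}.
\end{equation}
The effective density is
\begin{equation}\label{defm}
m(\pp):=\psi(z)-b(\xi,n)^{-1}I_\infty(\pp,v_\pp).
\end{equation}
It is $\Z^d$-periodic in $z$. The next lemma shows that it is determined by the local geometry.

\begin{lem}\label{column}
Let $V$ be as in case (H) or (D), and let $\pp=(\xi,\psi,n,z)$ be any parameter. Let $L$ be large and $T:=L^{1/(2d+3)}$. Let $\Theta$ be a smooth embedding of the closure of $\Omega_{n,z}\cap B(z,L)$ into $\overline\cU$, which sends the flat part of the boundary into $\Sigma$. Suppose that
\begin{equation}\label{chart}
\e+|\Theta-\mathrm{id}|+|\nabla\Theta-\mathrm I|+|X\circ\Theta-\xi|+|\nabla(\Psi\circ\Theta-\psi)|\leq CL^{-d}.
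\end{equation}
Then $|I_T(\pp,V\circ\Theta)-I_\infty(\pp,v_\pp)|\leq CT^{-1/2}$.
\end{lem}

\begin{proof}
Put $\tilde v:=V\circ\Theta$. Changing variables in \eqref{common2} shows that the field
\[
\det(\nabla\Theta)\Bigl[\cA\bigl(\Theta,X\circ\Theta,\nabla\tilde v(\nabla\Theta)^{-1}\bigr)+G'\circ\Theta\Bigr](\nabla\Theta)^{-T}
\]
is divergence free. By \eqref{lip} and \eqref{chart}, it differs from $\cA(y,\xi,\nabla\tilde v)$ by at most $CL^{-d}(1+|\nabla\tilde v|)$. Thanks to \eqref{carleson}, Lemma \ref{stab} applies to $v_\pp$ and $\tilde v$, with $\sigma=CL^{-d}$ and $\varrho=\Psi\circ\Theta-\psi$.

The integrand of $I_T$ is supported in a column of volume $CT$, contained in $B(z,2T)$. Since $\cQ$ is Lipschitz in $\eta$,
\[
|I_T(\pp,\tilde v)-I_T(\pp,v_\pp)|\leq CT^{1/2}\bigl(T^{d-\frac12}L^{-\frac12}+L^{-d}\bigr)^{1/2}\leq CT^{-1/2}.
\]
We conclude with \eqref{tailI}.
\end{proof}

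We shall also use the following consequence of \eqref{lip} and \eqref{carleson}. In $I_T(\pp,\tilde v)$, perturb the weight, the vector $n$ and the arguments $y,\xi$ by $O(L^{-d})$, and multiply $\nabla\tilde v$ by a matrix $\mathrm I+O(L^{-d})$. Then the integral changes by at most
\begin{equation}\label{freeze}
CL^{-d}T^d\leq CT^{-1/2}.
\end{equation}

\begin{lem}\label{mholder}
The function $m$ is bounded and uniformly H\"older continuous in $\pp$.
\end{lem}

\begin{proof}
Let $\pp$ and $\tilde\pp$ be at a small distance $s$, and put $L:=s^{-1/(d+1)}$. Take $V=v_{\tilde\pp}$ and $\Theta(y)=\tilde z+O(y-z)$, where $O$ is a rotation with $On=\tilde n$ and $|O-\mathrm I|\leq Cs$. Since $\mathcal B$ is bounded in $C^2$, the left-hand side of \eqref{chart} is at most $CsL=CL^{-d}$.

By \eqref{freeze}, $I_T(\pp,V\circ\Theta)=I_T(\tilde\pp,v_{\tilde\pp})+O(T^{-1/2})$. Lemma \ref{column} and \eqref{tailI} now give $|m(\pp)-m(\tilde\pp)|\leq CT^{-1/2}$, and $T^{-1/2}$ is a positive power of $s$.
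\end{proof}

\subsection{Reduction to a boundary integral}

To each $z\in\Sigma$ we attach a parameter. It is $\pp(z):=(\xi,\psi,n,z)$ in case (H), and
\[
\pp(z):=\bigl(\nabla u^0(\e z),\psi_{\e z},n(\e z),z\bigr)
\]
in case (D). For $1\leq R\leq r$, we define an average on $\Sigma$ by
\[
\mathcal M_Rq(z):=R^{1-d}\int_\Sigma\phi\Bigl(\frac{\tilde z-z}R\Bigr)q(\tilde z)\,dS(\tilde z).
\]
Its kernel is symmetric, and $\mathcal M_R1=1+O(\e R)$. Let $W$ be either $\partial_n\Phi$ or $b^T\partial_n\Phi$. By \eqref{holder} and $\e\leq C/r$, one has $|W-\mathcal M_RW|\leq C(R/r)^{1/2}\cP$. Hence, if $\int_{\Sigma\cap B(z,1)}|q|\,dS\leq C$ for all $z\in\Sigma$, then
\begin{equation}\label{average}
\Bigl|\int_\Sigma(q-\mathcal M_Rq)\cdot W\,dS\Bigr|\leq C(R/r)^{1/2}.
\end{equation}

The following formula plays the role of the expansion of the Poisson kernel in \cite{Pr13}. It requires no arithmetic assumption on $\Sigma$.

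\begin{theo}\label{poisson}
There is $\beta>0$ such that, for $h$ and $\Phi$ as in \eqref{datah}--\eqref{dual},
\[
\int_\cU V\cdot h=\int_\Sigma b\,m(\pp(z))\cdot\partial_n\Phi(z)\,dS(z)+\e^2\int_\cU f^1(\e y)\cdot\Phi+O(r^{-\beta}).
\]
\end{theo}

\begin{proof}
All terms are bounded, so we may assume that $r$ is large. Let $L:=r^{1/(d+2)}$ and $T:=L^{1/(2d+3)}$. We transform the integral of $\cQ[V]$ in \eqref{repf}.

The weight $\cP$ is comparable to a constant on unit balls. By \eqref{decay} and \eqref{weight}, the region $\{t>T\}$ contributes at most
\[
C\sum_{i\geq0}(2^iT)^{-3/2}\,2^iT\leq CT^{-1/2}.
\]
In $\{t<T\}$ we use the normal coordinates $y=z+tn(z)$, whose Jacobian is $1+O(\e T)$. By \eqref{holder},
\[
\nabla\Phi(y)=\partial_n\Phi(z)\otimes n(z)+O\bigl((T/r)^{1/2}\cP(y)\bigr).
\]
Put $q(z):=\int_0^T\cQ[V](z+tn(z))\,n(z)\,dt$. By \eqref{decay}, $q$ has bounded integrals on unit patches of $\Sigma$. Using \eqref{QP}, and then \eqref{average} with $R=1$, we find
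\begin{equation}\label{bulk}
\int_\cU\cQ[V]:\nabla\Phi=\int_\Sigma\mathcal M_1q\cdot\partial_n\Phi\,dS+O\bigl(T^{-1/2}+(T/r)^{1/2}\bigr).
\end{equation}

Fix $z\in\Sigma$. Let $y'\mapsto\Gamma(y')$ parametrize $\Sigma$ as a graph over its tangent plane at $z$, and set
\[
\Theta(z+y'+tn(z)):=\Gamma(y')+t\,n(\Gamma(y')).
\]
In case (H), $\Theta$ is the identity. In case (D), the curvatures of $\Sigma$ and their derivatives are $O(\e)$. So, for $\pp=\pp(z)$, the left-hand side of \eqref{chart} is at most $C\e L^2\leq CL^{-d}$.

Write $\mathcal M_1q(z)$ in the variables $(y',t)$. By \eqref{freeze}, it equals $I_T(\pp(z),V\circ\Theta)+O(T^{-1/2})$. Lemma \ref{column} and \eqref{defm} then give
\[
\mathcal M_1q(z)=b\bigl(\Psi(z)-m(\pp(z))\bigr)+O(T^{-1/2}+\e).
\]
Inserting this in \eqref{bulk}, and then in \eqref{repf}, proves the theorem.
\end{proof}

\section{Convergence to the tail and first-order expansion}\label{secerg}

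\subsection{Ergodicity along the boundary}

We define the tail by
\begin{equation}\label{defmu}
\mu(\xi,\psi,n):=\int_{\T^d}m(\xi,\psi,n,z)\,dz.
\end{equation}
It is H\"older continuous by Lemma \ref{mholder}. We write $\mu(\pp)$ for $\mu(\xi,\psi,n)$.

\begin{prop}\label{ergodic}
There is $\alpha\in(0,1]$ such that, for $h$ and $\Phi$ as in \eqref{datah}--\eqref{dual},
\[
\Bigl|\int_\cU V\cdot h-\int_\Sigma b\,\mu(\pp(z))\cdot\partial_n\Phi\,dS-\e^2\int_\cU f^1(\e y)\cdot\Phi\Bigr|\leq C\int_\Sigma\Delta(n(z),r)^\alpha\,\cP\,dS.
\]
\end{prop}

\begin{proof}
Let $R:=r^{1/3}$ and $q(z):=m(\pp(z))-\mu(\pp(z))$. Recall that $\Delta(n,r)\geq cr^{-1/3}$. By Theorem \ref{poisson}, \eqref{average} and \eqref{weight}, it suffices to prove that
\[
|\mathcal M_Rq(z)|\leq C\Delta(n(z),r)^\alpha\qquad(z\in\Sigma).
\]

On $\Sigma\cap B(z,R)$, the first three components of $\pp$ vary by $O(\e R)$. This patch lies within $O(\e R^2)$ of the tangent plane, and $\e R^2\leq Cr^{-1/3}$. Freeze $(\xi,\psi,n)$ at the point $z$. By Lemma \ref{mholder},
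\[
\mathcal M_Rq(z)=\int_{n^\perp}\phi(y')\bigl(m(\xi,\psi,n,z+Ry')-\mu(\xi,\psi,n)\bigr)\,dy'+O(r^{-\beta}).
\]

Now mollify $m(\xi,\psi,n,\cdot)$ on the torus at a scale $s>0$. This changes it by $O(s^\beta)$ and preserves its mean $\mu$. The other Fourier coefficients become $O((s|k|)^{-d-1})$. An integration by parts gives
\[
\Bigl|\int_{n^\perp}\phi(y')e^{2\pi iRk\cdot y'}\,dy'\Bigr|\leq\frac C{1+R|k-(k\cdot n)n|}.
\]
Therefore
\[
|\mathcal M_Rq(z)|\leq C\bigl(r^{-\beta}+s^\beta+s^{-d-1}\Delta(n,r)\bigr).
\]
We choose $s=\Delta(n,r)^{1/(d+1+\beta)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Part (1) is Proposition \ref{wp}. In case (H), $\mu$ and $b$ are constant. Green's formula and the decay of $\nabla\Phi$ give
\[
\int_\Sigma b\mu\cdot\partial_n\Phi\,dS=\mu\cdot\int_\cU h.
\]
Taking the supremum over $h$ in Proposition \ref{ergodic}, we obtain
\[
\fint_{D(y_0,r)}|v_\pp-\mu|\leq C\Delta(n,r)^\alpha\qquad(y_0\in\Sigma,\ r\geq1).
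\]
If $t=t(y)\geq t_0$, let $y_0$ be the projection of $y$ on $\Sigma$, and let $r=2t$. Then $B(y,t)\subset D(y_0,r)$, and \eqref{camp} with $e=\mu$ proves part (2). For $1\leq t\leq t_0$, the estimate follows from \eqref{decay}, because $\Delta(n,t)\geq c$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Let $\bar\mu$ denote the boundary datum in \eqref{ubar}. By definition, $\bar u^1$ satisfies
\begin{equation}\label{transp}
\int_\Omega\bar u^1\cdot h^0=\int_{\partial\Omega}b\bar\mu\cdot\partial_n\Phi^0\,dS+\int_\Omega f^1\cdot\Phi^0
\end{equation}
whenever $h^0\in L^\infty(\Omega)$, $-\nabla\cdot B^0(\nabla u^0)^*\nabla\Phi^0=h^0$ in $\Omega$, and $\Phi^0=0$ on $\partial\Omega$. The $W^{2,q'}$ estimates of \cite{ADN64} show that $\bar u^1$ exists, is unique, and belongs to $L^q(\Omega)$ for all $q<\infty$. It is smooth inside $\Omega$.

We apply Proposition \ref{ergodic} in case (D), with $r=\e^{-1}\operatorname{diam}\Omega$. After rescaling \eqref{transp}, the two terms subtracted there add up to $\int_\cU\bar u^1(\e y)\cdot h$. Taking the supremum over $h$ and using Jensen's inequality, we get
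\[
\bigl\|\e^{-1}(u^\e-U^\e)-\bar u^1\bigr\|_{L^1(\Omega)}\leq C\int_{\partial\Omega}\Delta(n(x),\e^{-1})^\alpha\,dS\leq C\Delta_\e^\alpha.
\]
By \eqref{decay} and Sobolev's inequality at the unit scale, $\e^{-1}(u^\e-U^\e)$ is bounded in $L^q(\Omega)$ for some $q>2$. Interpolation gives the same estimate in $L^2(\Omega)$, with a smaller $\alpha$. Since $\e\leq C\Delta_\e^3$, this proves \eqref{mainL2}.

For \eqref{mainH1}, let
\[
\tilde U:=U^\e+\e\bar u^1+\e^2D_\xi\chi\left(\tfrac x\e,\nabla u^0\right)\nabla\bar u^1.
\]
On compact subsets of $\Omega$, the flux of $\tilde U$ exceeds that of $U^\e$ by $\e BD_\xi F\,\nabla\bar u^1+O(\e^2)$. The tensor $BD_\xi F=D_\xi[a(y,F)]$ is divergence free in $y$, and its mean is $B^0$. We argue as for \eqref{residual}, and use \eqref{ubar} to cancel the term $\e f^1$. This gives, locally in $\Omega$,
\[
\nabla\cdot a\left(\tfrac x\e,\nabla\tilde U\right)+f=\nabla\cdot O(\e^2).
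\]
Thus $u^\e-\tilde U$ solves a linear system with elliptic coefficients and source $\nabla\cdot O(\e^2)$. Caccioppoli's inequality and \eqref{mainL2} yield \eqref{mainH1}. \qed

\subsection{Proof of Corollary \ref{cor}}

The first assertion follows by dominated convergence. For the others, the inequality $(1+s)^{-1}\leq s^{-1/2}$ gives
\[
\Delta_\e\leq\e^{1/6}\sum_{k\neq0}|k|^{-d-1}\int_{\partial\Omega}|k-(k\cdot n)n|^{-1/2}\,dS.
\]
The function $n\mapsto|k-(k\cdot n)n|^{-1/2}$ is bounded in $L^1(\mathbb S^{d-1})$, uniformly in $k\neq0$. If $\Omega$ is uniformly convex, its Gauss map is a diffeomorphism, so the series is finite. For a general $\Omega$, the integral of the series over all rotations of $\Omega$ is finite by Fubini's theorem. The series is then finite for almost every rotation. \qed

\section{The linearized system gives the wrong tail}\label{secex}

The function $\bar u^1$ solves a linear system. One might therefore hope to compute its boundary values from the linearization of \eqref{bl}. The following example shows that this fails.

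Take $N=1$, $\xi=0$ and
\[
a(\eta):=\eta+\tfrac12\bigl(\sqrt{1+|\eta|^2}-1\bigr)e_1.
\]
Assumptions (A1)--(A3) hold with $\lambda=\frac12$. All correctors vanish, so $B=H=\mathrm I$, $\mathcal R=0$ and $b=1$. The linearized equation is $\Delta v=0$, whose tail is $\int_{\T^d}\psi$. For the nonlinear equation, \eqref{defm} and \eqref{defmu} give
\[
\mu(0,\psi,n)=\int_{\T^d}\psi-\frac{n_1}2\int_{\T^d}\int_{\Omega_{n,z}}\phi(y')\Bigl(\sqrt{1+|\nabla v_\pp|^2}-1\Bigr)\,dy\,dz.
\]

Let $\psi$ be nonconstant, and let $n\notin\R\mathbb Q^d$ with $n_1\neq0$. No nonzero frequency of $\psi$ is parallel to $n$, so $\psi$ is nonconstant on some hyperplane orthogonal to $n$. The corresponding $v_\pp$ is nonconstant. Hence the inner integral is positive for some $z$ on that hyperplane. This integral is nonnegative, and it is continuous in $z$ by Lemma \ref{mholder}. We conclude that
\[
\mu(0,\psi,n)\neq\int_{\T^d}\psi.
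\]
For $f=g=0$ and $\varphi(x,\cdot)=\psi$, the nonlinearity therefore changes $u^\e$ at order $\e$ in the interior of $\Omega$, although $u^0=0$.

\end{document}
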